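# Large critical data for the two-dimensional Navier–Stokes equations: global existence, small obstacles and the Oseen vortex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the planar Navier–Stokes equations have a global solution, smooth for $t>0$ and obeying scale-invariant bounds, for every divergence-free datum in $\dot B^{-1+2/p}_{p,\infty}(\mathbb R^2)$, $p<\infty$. No smallness or symmetry is assumed. This covers $L^{2,\infty}$ and answers a question of Albritton, Guillod, Korobkov and Ren. For data in $L^{2,\infty}$ we also treat domains with no-slip boundary. As applications, we remove the small-circulation hypothesis from the vanishing obstacle theorem of Iftimie, Lopes Filho and Nussenzveig Lopes, and from the theorem of Gallay and Maekawa on convergence to the Oseen vortex in exterior domains.

## 1. Introduction

We consider, in a domain $\Omega\subset\mathbb R^2$,
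$$\partial_tu+u\cdot\nabla u+\nabla\pi=\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0 .$$
The scaling
$$u^\varepsilon(x,t)=\varepsilon^{-1}u(x/\varepsilon,t/\varepsilon^2)\tag{1.1}$$
maps solutions on $\Omega$ to solutions on $\varepsilon\Omega$. It preserves the norms of
$$L^2\subset L^{2,\infty}\subset\dot B^{-1+2/p}_{p,\infty}\qquad(2<p<\infty).$$
The last two spaces contain fields homogeneous of degree $-1$, whose energy is infinite even locally. The basic example is the point vortex $\mathcal K$, which evolves into the Oseen vortex $\Theta$:
$$\mathcal K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \Theta(x,t)=\mathcal K(x)\big(1-e^{-|x|^2/4t}\big).$$

### 1.1 Previous results

**Existence for large critical data.** Beyond Leray's $L^2$ theory, global solutions were known for the following data.

- Data on $\mathbb R^2$ whose vorticity is a finite measure (Cottet; Giga, Miyakawa and Osada [GMO]). Uniqueness is proved in [GW, GG].
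- Data in $\dot B^{-1+2/p}_{p,q}(\mathbb R^2)$ with $p,q<\infty$ [GP], and in the closure of the Schwartz class in $BMO^{-1}$ [Ge]. These spaces contain no nonzero $-1$-homogeneous field.
- Data in $L^{2,\infty}$ whose local singularities are small [KY].
- Large self-similar data [AGKR, GLX1] and large discretely self-similar data [GLX2] on $\mathbb R^2$.
- One large point vortex in a half-plane [DaG, WYZ].

In three dimensions, global weak solutions exist for all data in $L^{3,\infty}$ and in $\dot B^{-1+3/p}_{p,\infty}$, $p<\infty$ [BSS, AB]. Albritton, Guillod, Korobkov and Ren point out that the direct analogues of the underlying estimates fail in two dimensions. They ask "whether existence itself may fail for non-self-similar $u_0$ belonging to critical spaces like $L^{2,\infty}$", and regard failure as plausible [AGKR, §1.3].

On the torus, Cheskidov and Hou [CH] have since constructed solutions from arbitrary distributional data by convex integration. Our subject is different. We work on the plane and in domains with boundary, and we prove a priori bounds, in terms of a critical norm, for the solutions obtained by regularising the datum.

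**Flows with circulation around an obstacle.** The limit of the flow around a shrinking obstacle was identified in [ILL] for small circulation. Removing the smallness is listed there as an open problem. In a fixed exterior domain, convergence to $\alpha\Theta$ as $t\to\infty$ was known only for small $|\alpha|$ [IKL, GM, Ma], although on $\mathbb R^2$ it holds for all $\alpha$ [GW]. As noted in [GM], for large $\alpha$ it was not even known that the solution stays bounded in $L^{2,\infty}$.

### 1.2 Results

Call $\Omega$ *admissible* if it is $\mathbb R^2$, a half-plane, or a smooth bounded or exterior domain. Let $P$ be the Helmholtz projection and $S(t)=e^{-tA}$ the Stokes semigroup. Set
$$L^{2,\infty}_\sigma=L^{2,\infty}\cap(L^{4/3}_\sigma+L^4_\sigma),\qquad \|f\|_{2,\infty}=\sup_{\lambda>0}\lambda\,|\{|f|>\lambda\}|^{1/2},$$
$$\mathcal DF(t)=\int_0^tS(t-s)P\operatorname{div}F(s)\,ds .$$
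An *$L^r$-mild solution* on $(0,T_*)$ is a function $u\in C((0,T_*);L^r_\sigma)$ such that $t^{1/2-1/r}\|u(t)\|_r$ is bounded near $t=0$ and
$$u=S(t)u_0-\mathcal D(u\otimes u).$$
We use $r=4$ in general domains and $2<r<\infty$ on $\mathbb R^2$. Fields on $\Omega$ are extended by zero. We write $\|\cdot\|$ for the $L^2$ norm.

**Theorem A.** *Let $\Omega$ be admissible, $u_0\in L^{2,\infty}_\sigma(\Omega)$ and $N=\max(1,\|u_0\|_{2,\infty})$. There is a global $L^4$-mild solution with datum $u_0$. For every $L^4$-mild solution, $v=u-S(t)u_0$ satisfies*
$$\|v(t)\|^2+\int_{t/2}^t\|\nabla v\|^2ds\le CN^4,\qquad t^{\frac12-\frac1p}\|u(t)\|_p\le C(p,N)\quad(2<p<\infty)$$
*throughout its interval of existence. In particular $\sup_t\|u(t)\|_{2,\infty}\le CN^2$. The constants depend on $\Omega$ but are unchanged when $\Omega$ is dilated.*

**Theorem B.** *Let $2<p<\infty$, and let $u_0\in\dot B^{-1+2/p}_{p,\infty}(\mathbb R^2)$ be divergence free with norm at most $B$. There is a global $L^p$-mild solution with datum $u_0$, smooth for $t>0$, such that*
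$$\sup_{t>0}\Big(t^{\frac12-\frac1p}\|u(t)\|_p+t^{\frac12}\|u(t)\|_\infty\Big)\le C(p,B).$$

**Theorem C.** *Let $\Omega$ be a smooth exterior domain. Let $u_{0,\varepsilon}\in L^{2,\infty}_\sigma(\varepsilon\Omega)$ be bounded in $L^{2,\infty}$ and converge in distributions, as $\varepsilon\to0$, to $\mathcal K*\omega_0$, where $\omega_0$ is any finite measure. Let $u_\varepsilon$ be global $L^4$-mild solutions on $\varepsilon\Omega$ with these data. Then $u_\varepsilon(t)\to u(t)$ in $L^4_{\rm loc}(\mathbb R^2)$ for every $t>0$, where $u$ is the unique $L^4$-mild solution on $\mathbb R^2$ with initial vorticity $\omega_0$.*

The data of [ILL], with a fixed smooth vorticity $\omega$ and circulation $\gamma$ around the obstacle, satisfy these hypotheses with $\omega_0=\omega+\gamma\delta_0$ [ILL, §§3–4]. Here $\gamma$ is arbitrary.

**Theorem D.** *Let $\Omega$ be a smooth exterior domain. Let $\chi$ be a smooth radial function that vanishes on a disc containing the obstacle and equals $1$ near infinity. Let $\alpha\in\mathbb R$ be arbitrary and $u_0=\alpha\chi\Theta(1)+y_0$, where*
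$$y_0\in L^{2,\infty}_\sigma(\Omega),\qquad \lambda^2|\{|y_0|>\lambda\}|\to0\quad\text{as }\lambda\to0 .\tag{1.2}$$
*Every global $L^4$-mild solution has the following properties as $t\to\infty$.*

1. *For $2<p<\infty$, $\ t^{1/2-1/p}\|u(t)-\alpha\Theta(t)\|_{L^p(\Omega)}\to0$.*
2. *If $y_0\in L^2_\sigma$, the same holds for $p=2$.*
3. *If $y_0\in L^2_\sigma\cap L^q$ with $1<q<2$, then $\|u(t)-\alpha\Theta(t)\|_{L^p(\Omega)}=O(t^{1/p-1/q})$ for $2\le p<\infty$.*

Every $y_0\in L^2_\sigma$ satisfies (1.2). The rate in part 3 is the one obtained in [GM] for small $\alpha$.

We do not claim uniqueness in Theorems A and B; the computations in [AGKR] indicate that it fails. We also do not treat general large data in $BMO^{-1}$.

### 1.3 Method

Scaling plays a similar role here and in the work of Dolce and Gallagher [DG]. They cut off a $-1$-homogeneous vortex at the microscopic length $\varepsilon$ of the Boltzmann equation and observe that the scaling (1.1) removes $\varepsilon$ from the problem. So the core does not become perturbative as $\varepsilon\to0$, and this limit at a fixed time is a long-time limit in $t/\varepsilon^2$. They study the initial layer $t\ll\varepsilon^2$ by a Taylor expansion, which we do not use.

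The same scaling holds here, with $\varepsilon$ a mollification length or the size of an obstacle. Related rescalings appear in [IKL]. All four theorems rest on one point: the deviation $v$ created in the initial layer must not accumulate over the $\log(t/\varepsilon^2)$ dyadic time scales that follow.

Two inequalities prevent accumulation.

- The energy of $v$ gains at most a constant per dyadic scale. This extends the logarithmic energy estimate of [GM], using a splitting of Calderón's type [Ca].
- A large energy $M^2$ dissipates at least about $M$ per dyadic scale. This comes from a negative-norm estimate in the spirit of [BM].

Lemma 1 compares the two on a window whose length depends on $M$. This replaces the Gronwall argument that requires small circulation in [GM].

For Besov data, the logarithmic estimate needs a further device. We transport each frequency block of the small part of the datum by the *full* velocity, somewhat as in Vishik's work on the Euler equations [Vi]. The interaction with the rest of the solution is then a commutator, which the dissipation absorbs.

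## 2. Preliminaries

### 2.1 Standard facts

Let $H=L^2_\sigma$, and let $V=D(A^{1/2})$ be the closure of $C^\infty_{c,\sigma}(\Omega)$ in $H^1$. Our convention is $\operatorname{div}(f\otimes g)=\sum_k\partial_k(f^kg)$. For $w\in V$, $u\in L^4_\sigma$ and $2\le q<\infty$,
$$\|w\|_q\le C\|w\|^{2/q}\|\nabla w\|^{1-2/q},\qquad\langle u\otimes w,\nabla w\rangle=0.$$

In an admissible domain, $P$ is bounded on $L^q$, $S(t)$ is strongly continuous on $L^q_\sigma$, and
$$\|S(t)Pf\|_r\le Ct^{\frac1r-\frac1q}\|f\|_q\qquad(1<q\le r<\infty).\tag{2.1}$$
For exterior domains see [BV, DS, MS]. The constants are invariant under dilation of $\Omega$.

The spectral theorem gives $\|\nabla S(t)\varphi\|\le\min(\|\nabla\varphi\|,t^{-1/2}\|\varphi\|)$. For $F$ with values in $L^2$, the operator $\mathcal D$ is defined by duality:
$$\langle\mathcal DF(t),\varphi\rangle=-\int_0^t\langle F(s),\nabla S(t-s)P\varphi\rangle\,ds.\tag{2.2}$$
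Together with (2.1), this yields
$$\|\mathcal DF(t)\|_q\le C\int_0^t(t-s)^{\frac1q-1}\|F(s)\|\,ds\qquad(2\le q<\infty).\tag{2.3}$$
When $\mathcal DF(t)\in V$, the choice $\varphi=\mathcal DF(t)$ in (2.2) gives
$$\|\mathcal DF(t)\|^2\le\|\nabla\mathcal DF(t)\|\int_0^t\|F(s)\|\,ds.\tag{2.4}$$

Suppose $w$ solves $\partial_tw+Aw=P\operatorname{div}F$ on $[s,T]$ in the mild sense, with $w(s)\in H$ and $F\in L^2(s,T;L^2)$. Then $w\in C([s,T];H)\cap L^2(s,T;V)$ and
$$\tfrac12\tfrac d{dt}\|w\|^2+\|\nabla w\|^2=-\langle F,\nabla w\rangle.\tag{2.5}$$

On $\mathbb R^2$ we also have
$$\|e^{t\Delta}P\operatorname{div}F\|_q\le Ct^{-\frac12+\frac1q-\frac1m}\|F\|_m\qquad(1<m\le q\le\infty).\tag{2.6}$$

Put $\sigma=1-2/r$. By (2.3) or (2.6), an $L^r$-mild solution satisfies, for $0<t_1<t_2$ and some $C_0\ge1$,
$$\|u(t_2)\|_r\le C_0\|u(t_1)\|_r+C_0\int_{t_1}^{t_2}(t_2-s)^{\frac\sigma2-1}\|u(s)\|_r^2\,ds.\tag{2.7}$$
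By the usual contraction argument, a datum in $L^r_\sigma$ has a local solution, which continues as long as its $L^r$ norm stays bounded.

On $\mathbb R^2$, $L^r$-mild solutions are smooth for $t>0$. By the smoothing in this local theory and by scaling, a bound on $t^{\sigma/2}\|u(t)\|_r$ gives bounds
$$\|\nabla^ku(t)\|_q\le C_kt^{\frac1q-\frac{k+1}2}\qquad(k\ge0,\ r\le q\le\infty).\tag{2.8}$$

### 2.2 Three lemmas

**Lemma 1.** *Let $v\in C((0,T_0];H)\cap L^2_{\rm loc}((0,T_0];V)$ with $M=\sup_t\|v(t)\|<\infty$. Let $K,N\ge1$. Assume that, for $0<s\le T\le T_0$,*
$$\|v(T)\|^2+\int_s^T\|\nabla v\|^2dt\le K\Big(\|v(s)\|^2+N^4+N^2\log\frac Ts\Big),\tag{E}$$
*and that, for almost every $t$,*
$$\|v(t)\|^2\le K(M+N^2)\,\|\nabla v(t)\|\Big(\sqrt t+\int_0^t\|\nabla v\|\,ds\Big).\tag{F}$$
*Then $M\le384K^4N^2$.*

*Proof.* We may assume $M\ge8KN^2$. Put $\ell=M^2/(8KN^2)$, and choose $T$ with $\|v(T)\|^2\ge M^2/2$. Since $KN^4\le M^2/8$ and $KN^2\ell=M^2/8$, (E) gives
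$$\|v(s)\|^2\ge\frac{M^2}{4K}\qquad\text{for }e^{-\ell}T\le s\le T.\tag{2.9}$$

Write $t=e^\tau$ and define
$$d(\tau)=\sqrt t\,\|\nabla v(t)\|,\qquad\bar d(\tau)=\frac1{\sqrt t}\int_0^t\|\nabla v\|\,ds=\int_0^\infty e^{-\rho/2}d(\tau-\rho)\,d\rho.$$
By (E), $\int_Jd^2\,d\tau\le2KM^2$ for every interval $J\subset(-\infty,\log T_0]$ of length $\ell$. Minkowski's inequality gives $\|\bar d\|_{L^2(J)}\le2\sqrt{2K}\,M$. Since $\sqrt\ell\le M$, we get $\|1+\bar d\|_{L^2(J)}\le3\sqrt{2K}\,M$.

By (F), $\|v\|^2\le2KM\,d\,(1+\bar d)$. Integrate this over $J=[\log T-\ell,\log T]$ and use (2.9):
$$\frac{M^2\ell}{4K}\le2KM\cdot\sqrt{2K}M\cdot3\sqrt{2K}M=12K^2M^3.$$
Thus $\ell\le48K^3M$, which is the claim. ∎

The next lemma is Leray's argument for lower bounds on blow-up rates.

**Lemma 2.** *If an $L^r$-mild solution satisfies $\int_{t/2}^t\|u\|_r^{2/\sigma}ds\le L$, then $t^{\sigma/2}\|u(t)\|_r\le C(L,C_0,r)$.*

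*Proof.* Let $Y=\|u\|_r^{2/\sigma}$, and assume $Y(t)>0$. By (2.7) and continuity, there is $\gamma>0$ such that $(t-s)Y(s)\le\gamma$ implies $\|u(t)\|_r\le2C_0\|u(s)\|_r$. Hence, for all $s<t$,
$$Y(s)\ge\frac{\gamma'}{t-s+1/Y(t)}.$$
Integrating over $(t/2,t)$ gives $\gamma'\log(1+tY(t)/2)\le L$. ∎

**Lemma 3.** *Let $\Omega_n$ be dilates of one admissible domain, with Duhamel operators $\mathcal D_n$. Suppose $\|F_n(s)\|\le Cs^{-\beta}$ on $(0,T]$, with $\beta<1$. Then a subsequence of $v_n=\mathcal D_nF_n$ converges in $L^4_{\rm loc}(\mathbb R^2)$ at every $t\in(0,T]$. Each $v_n$ belongs to $C((0,T];L^4)$.*

*Proof.* Work on a compact subinterval of $(0,T]$. There $v_n$ is bounded in $L^2\cap L^8$ by (2.3). For small $h$ and $t\le t'\le t+h$,
$$v_n(t')=S_n(h+t'-t)\,v_n(t-h)+O_{L^2}(\sqrt h).$$
The first term is $O(h^{-1/2})$ in $H^1(\mathbb R^2)$, and its derivative in $t'$ is $O(1/h)$ in $L^2$. So $(v_n)$ is equicontinuous in $L^2$, and by Rellich's theorem it is pointwise precompact in $L^2_{\rm loc}$. Apply the Arzelà–Ascoli theorem and interpolate with $L^8$. ∎

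## 3. Proof of Theorem A

**Step 1: splitting the linear flow.** Let $f_\lambda=u_0\mathbf 1_{\{|u_0|\le\lambda\}}$ and $f^\lambda=u_0-f_\lambda$. Integrating the distribution function gives, for $p>2$ and $\lambda'\ge\lambda$,
$$\|f_\lambda\|_p^p\le C_pN^2\lambda^{p-2},\qquad\|f^\lambda\|_{4/3}^{4/3}\le3N^2\lambda^{-2/3},\qquad\|f^\lambda-f^{\lambda'}\|^2\le N^2\Big(1+2\log\frac{\lambda'}\lambda\Big).\tag{3.1}$$
Take $\lambda'=Nt^{-1/2}$. By (2.1), $\|S(t)Pf^{\lambda'}\|\le CN$ and
$$\|S(t)u_0\|_p\le C_pNt^{\frac1p-\frac12}\qquad(2<p<\infty).\tag{3.2}$$

Given $T>0$, take $\lambda=N^{-1}T^{-1/2}$ and write $S(t)u_0=b+c$, where $b=S(t)Pf_\lambda$ and $c=S(t)Pf^\lambda$. For $0<t\le T$ we have $\lambda'/\lambda=N^2\sqrt{T/t}\ge1$. Writing $f^\lambda=(f^\lambda-f^{\lambda'})+f^{\lambda'}$, we obtain
$$\|b(t)\|_4^4\le\frac CT,\qquad\|c(t)\|^2\le C\Big(N^4+N^2\log\frac Tt\Big).\tag{3.3}$$

**Step 2: the a priori bound.** Let $u$ be an $L^4$-mild solution on $(0,T_*)$, and fix $T_0<T_*$. By (2.3), $v=-\mathcal D(u\otimes u)$ satisfies $M=\sup_{t\le T_0}\|v(t)\|<\infty$.

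Let $0<s<T\le T_0$, and take $b,c$ as in Step 1. Apply (2.5) to $w=v+c=u-b$:
$$\tfrac12\tfrac d{dt}\|w\|^2+\|\nabla w\|^2=\langle u\otimes b,\nabla w\rangle\le\|b\|_4^2\|\nabla w\|+C\|b\|_4\|w\|^{1/2}\|\nabla w\|^{3/2}.$$
By Young's inequality and (3.3),
$$\tfrac d{dt}\|w\|^2+\|\nabla w\|^2\le\frac CT(1+\|w\|^2).$$
The time interval has length less than $T$, so
$$\|w(T)\|^2+\int_s^T\|\nabla w\|^2\le C(1+\|w(s)\|^2).$$
Also $\|c(T)\|^2+2\int_s^T\|\nabla c\|^2=\|c(s)\|^2$. Since $v=w-c$, (3.3) gives (E) with $K$ depending only on $\Omega$.

By (3.2),
$$\|u\otimes u\|\le C\big(N^2t^{-1/2}+M\|\nabla v\|\big),$$
so (2.4) gives (F). Lemma 1 now yields $M\le CN^2$, independently of $T_0$.

By (E), $\int_{t/2}^t\|\nabla v\|^2\le CN^4$. Hence $\int_{t/2}^t\|u\|_4^4\le CN^8$, and Lemma 2 gives $t^{1/4}\|u(t)\|_4\le C(N)$. The other $L^p$ bounds follow from (2.3) and (3.2). The bound in $L^{2,\infty}$ follows because $S(t)$ is uniformly bounded on $L^{2,\infty}_\sigma$, by interpolation.

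**Step 3: existence.** Regularise at length $\varepsilon$ by taking the datum $S(\varepsilon^2)u_0\in L^4_\sigma$. Its $L^{2,\infty}$ norm is at most $CN$. By Step 2, its local solution $u_\varepsilon$ is global and satisfies $\|u_\varepsilon(t)\|_4\le C(N)t^{-1/4}$.

We have $S(t+\varepsilon^2)u_0\to S(t)u_0$ in $L^4$. By Lemma 3 and a diagonal argument, along a sequence $\varepsilon\to0$, $u_\varepsilon(t)\to u(t)$ in $L^4_{\rm loc}$ for every $t>0$. Thus $u_\varepsilon\otimes u_\varepsilon\rightharpoonup u\otimes u$ in $L^2$ at every time $s$, with norms at most $Cs^{-1/2}$.

Dominated convergence in (2.2) gives $u=S(t)u_0-\mathcal D(u\otimes u)$. Continuity in $L^4$ follows from the last assertion of Lemma 3. ∎

## 4. Proof of Theorem B

In this section $\Omega=\mathbb R^2$, $r=2p>4$ and $\sigma=1-2/r$.

Let $\Delta_j$, $j\in\mathbb Z$, be Littlewood–Paley projections with symbols supported in $2^{j-1}\le|\xi|\le2^{j+1}$. The hypothesis reads
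$$\|\Delta_ju_0\|_p\le B\,2^{j(1-2/p)}.$$
We use two more multipliers, with $\phi$ and $\psi$ smooth, real and radial:

- $\Pi_j=P\phi(2^{-j}D)$, where $\phi=1$ on $\frac12\le|\xi|\le2$ and $\phi$ is supported in $\frac14\le|\xi|\le4$;
- $Q_j=\psi(2^{-j}D)$, where $\psi(0)=1$ and $\psi$ is supported in $|\xi|<\frac14$.

Then $\Pi_j\Delta_j=P\Delta_j$ and $\Pi_jQ_j=0$. The kernel of $\Pi_j$ is $k_j=4^jk(2^j\cdot)$, with $k$ a Schwartz matrix.

### 4.1 Two linear estimates

The first estimate gives decay at rate $4^j$ with no dependence on the drift.

**Lemma 4.** *There is $\kappa=\kappa(r)>0$ with the following property. Let $u$ be divergence free and bounded, with bounded spatial derivatives, on $[0,T_0]\times\mathbb R^2$. Let $g(0)\in L^r$ and $f\in L^1(0,T_0;L^r)$. Then the solution of the scalar equation*
$$\partial_tg+u\cdot\nabla g-\Delta g+2\kappa4^jQ_jg=f$$
*satisfies*
$$\|g(t)\|_r\le e^{-\kappa4^jt}\|g(0)\|_r+\int_0^te^{-\kappa4^j(t-s)}\|f(s)\|_r\,ds.$$

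*Proof.* The equation is a lower-order perturbation of the heat equation, so it is well posed in $L^r$. By scaling and density we may take $j=0$ and smooth data.

Put $G=|g|^{r-2}g$ and $I=\int|g|^{r-2}|\nabla g|^2$. When we test with $G$, the drift disappears:
$$\tfrac1r\tfrac d{dt}\|g\|_r^r+(r-1)I+2\kappa\|g\|_r^r=2\kappa\langle g,G-Q_0G\rangle+\langle f,G\rangle.$$
The kernel of $Q_0$ has integral one. With Hölder's inequality this gives
$$\|G-Q_0G\|_{r'}\le C\|\nabla G\|_{r'}\le C\|g\|_r^{r/2-1}I^{1/2}.$$
So the first term on the right is at most $(r-1)I+C\kappa^2\|g\|_r^r$. Choose $\kappa$ with $C\kappa\le1$. Then $\frac d{dt}\|g\|_r+\kappa\|g\|_r\le\|f\|_r$. ∎

For a sequence $g=(g_j)$ of vector fields with $\sum_j\|g_j\|_r<\infty$, put $b[g]=\sum_j\Pi_jg_j$. For a vector field $h$ in $L^2$ or $L^r$, let $\mathcal C(h,g)$ be the tensor whose $k$-th row is
$$\sum_j\big(\Pi_j(h^kg_j)-h^k\,\Pi_jg_j\big).$$
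By construction,
$$\sum_j\Pi_j\operatorname{div}(h\otimes g_j)=P\operatorname{div}\big(h\otimes b[g]+\mathcal C(h,g)\big).\tag{4.1}$$
By Hölder's inequality,
$$\|\mathcal C(h,g)\|_{r/2}\le C\|h\|_r\sum_j\|g_j\|_r.\tag{4.2}$$

**Lemma 5.** *If in addition $\|g_j\|_r\le\delta2^{j\sigma}$ for all $j$, then $\|\mathcal C(h,g)\|\le C\delta\|\nabla h\|$ for every $h\in H^1$.*

*Proof.* We treat one component of $h$. Put $h_i=\Delta_ih$, $\eta_i=\|\nabla h_i\|$ and $T_{ij}=\Pi_j(h_ig_j)-h_i\Pi_jg_j$. Then
$$T_{ij}(x)=\int k_j(y)\big(h_i(x-y)-h_i(x)\big)g_j(x-y)\,dy.$$
Let $\frac1q=\frac12-\frac1{2r}$ and $\frac1m=\frac12+\frac1{2r}$. The inequalities of Hölder and Bernstein give
$$\|T_{ij}\|_m\le C\min(1,2^{i-j})\|h_i\|_q\|g_j\|_r\le C\delta\min(1,2^{i-j})\,2^{i/r-i}\,2^{j\sigma}\eta_i.$$
The product of the dyadic factors is $2^{-j/r}2^{-(j-i)/r}$ if $i\le j$, and $2^{-i/r}2^{-(i-j)\sigma}$ if $i>j$. Put $n=\max(i,j)$. Since $\sigma\ge1/r$, both are at most $2^{-n/r}2^{-|i-j|/r}$.

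The spectrum of $T_{ij}$ lies in a ball of radius $C2^n$. So $\Delta_lT_{ij}=0$ for $l>n+C$, and Bernstein's inequality from $L^m$ to $L^2$ gives
$$\|\Delta_lT_{ij}\|\le C\delta\,2^{-(|l-n|+|i-j|)/r}\eta_i\le C\delta\,2^{-(|l-i|+|i-j|)/(2r)}\eta_i.$$
The last step uses $|l-i|\le|l-n|+|i-j|$. Sum over $j$ and then over $i$, and take the $\ell^2$ norm in $l$ using Young's inequality. ∎

### 4.2 Decomposition of the solution

Regularise the datum by $u_{0,n}=\sum_{|j|\le n}\Delta_ju_0$, which lies in every $W^{k,r}$. Let $u$ be its maximal smooth solution on $[0,T_*)$, and fix $T_0<T_*$. The constants denoted by $C$ below do not depend on $n$ or $T_0$.

**Splitting the datum.** Let $\delta>0$ be small, depending only on $r$, and put $\theta=\delta^2/B$. For $|j|\le n$ write $\Delta_ju_0=g_j^0+h_j^0$, where $g_j^0$ is the part on which $|\Delta_ju_0|\le\theta2^j$. For $|j|>n$ put $g_j^0=h_j^0=0$. Then
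$$\|g_j^0\|_r\le\delta2^{j\sigma},\qquad\|h_j^0\|^2\le\theta^{2-p}B^p.$$
Thus $u_{0,n}=b[g^0]+c_0$, where $c_0=\sum_j\Pi_jh_j^0$ lies in every $H^k$ and
$$\sup_j\|\Delta_jc_0\|\le C(p,B).\tag{4.3}$$

**The small part.** With $u$ regarded as given, we solve
$$\partial_tg_j+u\cdot\nabla g_j-\Delta g_j+2\kappa4^jQ_jg_j=\Delta_j\operatorname{div}\mathcal C(b[g],g),\qquad g_j(0)=g_j^0\qquad(j\in\mathbb Z).\tag{4.4}$$
We work with sequences $g_j\in C([0,T_0];L^r)$ and the norm
$$\|g\|_X=\sup_{j,t}\,2^{-j\sigma}(1+4^jt)^\sigma\|g_j(t)\|_r.$$
Summing two geometric series gives $\sum_j\|g_j(t)\|_r\le C\|g\|_Xt^{-\sigma/2}$. By (4.2) and Bernstein's inequality,
$$\|\Delta_j\operatorname{div}\mathcal C(b[g'],g)(t)\|_r\le C2^{j(2-\sigma)}t^{-\sigma}\|g\|_X\|g'\|_X.$$
Moreover,
$$2^{j(2-\sigma)}\int_0^te^{-\kappa4^j(t-s)}s^{-\sigma}ds\le C2^{j\sigma}\frac{(4^jt)^{1-\sigma}}{1+4^jt}\le C2^{j\sigma}(1+4^jt)^{-\sigma}.$$
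Apply Lemma 4 componentwise. It turns (4.4) into a fixed point problem in $X$, with a free term of norm at most $C\delta$ and a bilinear term of norm at most $C$. Here $C$ depends only on $r$, and not on $u$.

For small $\delta$ there is therefore a solution with $\|g\|_X\le C\delta$. Put $b=b[g]$. Decreasing $\delta$ and using Lemma 5, we obtain
$$\|b(t)\|_r\le C\delta t^{-\sigma/2},\qquad\|\mathcal C(h,g(t))\|\le\tfrac14\|\nabla h\|\quad(h\in H^1,\ t>0).\tag{4.5}$$

**The remainder.** Put $w=u-b$. Apply $\Pi_j$ to (4.4), which removes the term containing $Q_j$, and sum the Duhamel formulas. The tensors converge in $L^1(0,T_0;L^{r/2})$. By (4.1),
$$b=e^{t\Delta}b[g^0]-\mathcal D\big(u\otimes b+\mathcal C(u,g)-\mathcal C(b,g)\big).$$
Subtract this from the equation for $u$. With $c=e^{t\Delta}c_0$, we get
$$w=c+\mathcal Tw,\qquad\mathcal Th:=\mathcal D\big(\mathcal C(h,g)-u\otimes h\big).\tag{4.6}$$

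We check that $w$ has finite energy. For $\Lambda>0$ consider the two norms
$$\sup_{0<t\le T_0}e^{-\Lambda t}t^{\sigma/2}\|h(t)\|_r,\qquad\Big(\int_0^{T_0}e^{-2\Lambda t}\big(\|\nabla h\|^2+\Lambda\|h\|^2\big)dt\Big)^{1/2}.$$
In the first, (2.6) and (4.2) show that $\mathcal T$ has norm at most $C\delta+C\Lambda^{-\sigma/2}\sup_{t\le T_0}\|u\|_r$. In the second, (2.5) and (4.5) show that it has norm at most $\frac14+\Lambda^{-1/2}\sup_{t\le T_0}\|u\|_\infty$. For small $\delta$ and large $\Lambda$, both bounds are less than $1$.

The first norm of $w$ is finite, so $w=\sum_{k\ge0}\mathcal T^kc$. This series also converges in the second norm. Hence $w\in L^2(0,T_0;V)$, and (4.6) then gives $w\in C([0,T_0];H)$. The number $\Lambda$ plays no further role.

### 4.3 The uniform bound

From now on constants may depend on $p$ and $B$. Put $v=w-c$ and $M=\sup_{t\le T_0}\|v(t)\|<\infty$. By (4.3),
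$$\|\nabla c(t)\|\le Ct^{-1/2},\qquad\|c(t)\|_q\le C_qt^{\frac1q-\frac12}\quad(2<q\le\infty).\tag{4.7}$$

**Proof of (E).** Let $0<s<T\le T_0$ and $c_T(t)=c(t+T)$. By Plancherel's theorem,
$$\|c(s)-c_T(s)\|^2\le\|c(s)\|^2-\|c_T(s)\|^2=2\int_s^{s+T}\|\nabla c\|^2\le C\Big(1+\log\frac Ts\Big).\tag{4.8}$$
Let $z=w-c_T$. By (4.6) and (2.5), and because $\langle u\otimes z,\nabla z\rangle=0$,
$$\tfrac12\tfrac d{dt}\|z\|^2+\|\nabla z\|^2=\big\langle u\otimes c_T-\mathcal C(z+c_T,g),\nabla z\big\rangle.$$
Write $u=b+c_T+z$ and note that $\frac1r+\frac\sigma2=\frac12$. For $t\le T$, (4.5) and (4.7) give
$$\|u\otimes c_T\|\le\|b\|_r\|c_T\|_{2/\sigma}+\|c_T\|_4^2+\|c_T\|_\infty\|z\|\le CT^{-1/2}\big((T/t)^{\sigma/2}+\|z\|\big),$$
$$\|\mathcal C(z+c_T,g)\|\le\tfrac14\|\nabla z\|+CT^{-1/2}.$$
Therefore
$$\tfrac d{dt}\|z\|^2+\|\nabla z\|^2\le\frac CT\big(\|z\|^2+(T/t)^\sigma\big).$$
Since $\sigma<1$, Gronwall's lemma yields
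$$\|z(T)\|^2+\int_s^T\|\nabla z\|^2\le C(1+\|z(s)\|^2).$$
Finally $v=z-(c-c_T)$, and $c-c_T$ is a heat flow whose energy at time $s$ is bounded by (4.8). This proves (E) with $N=1$.

**Proof of (F).** We have $v=\mathcal DF$ with $F=\mathcal C(w,g)-(b+w)\otimes w$ and $w=c+v$. Note that
$$t^{-\sigma/2}\|v\|_{2/\sigma}\le C\big(t^{-1/2}\|v\|\big)^\sigma\|\nabla v\|^{1-\sigma}\le C\big(Mt^{-1/2}+\|\nabla v\|\big).$$
With (4.5) and (4.7), this gives
$$\|F\|\le\|\nabla w\|+\|b\|_r\|w\|_{2/\sigma}+\|w\|_4^2\le C(1+M)\big(t^{-1/2}+\|\nabla v\|\big).$$
So (2.4) gives (F) with $N=1$.

**Conclusion.** Lemma 1 and (E) give $M^2+\int_{t/2}^t\|\nabla v\|^2\le C$. Consequently $\|v\|_r^{2/\sigma}\le C\|\nabla v\|^2$. Since $u=b+c+v$, we obtain $\int_{t/2}^t\|u\|_r^{2/\sigma}\le C$. Lemma 2 yields
$$t^{\sigma/2}\|u(t)\|_r\le C(p,B),$$
uniformly in $n$ and $T_0$. Hence $T_*=\infty$.

The $L^\infty$ bound follows from (2.8). Since $r=2p$, (2.6) gives
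$$\|u(t)\|_p\le CBt^{\frac1p-\frac12}+C\int_0^t(t-s)^{-\frac12}s^{\frac1p-1}ds\le Ct^{\frac1p-\frac12}.$$

By (2.8) and the equation, a subsequence of the regularised solutions converges locally uniformly on $(0,\infty)\times\mathbb R^2$, with all derivatives, as $n\to\infty$. Also $e^{t\Delta}u_{0,n}\to e^{t\Delta}u_0$ in $L^p$. The uniform bounds allow dominated convergence in Duhamel's formula, tested against a fixed function. The limit is the required solution. ∎

## 5. Proof of Theorem C

Let $\varepsilon_n\to0$, and write $V_n,A_n,P_n,S_n,\mathcal D_n$ for the objects attached to $\varepsilon_n\Omega$. We regard $P_n$ as an orthogonal projection on $L^2(\mathbb R^2)$. Symbols without an index refer to $\mathbb R^2$.

**Lemma 6.** *For $\varphi\in L^2(\mathbb R^2)$ and $t>0$, $S_n(t)P_n\varphi\to e^{t\Delta}P\varphi$ in $H^1(\mathbb R^2)$. Consequently, if $F_n$ is as in Lemma 3 and $F_n(s)\rightharpoonup F(s)$ in $L^2$ for every $s$, then $\mathcal D_nF_n(t)\rightharpoonup\mathcal DF(t)$ in $L^2$.*

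*Proof.* We first show that divergence-free test fields vanishing near $0$ are dense in $V$. Let $\psi,\eta\in C_c^\infty$, with $\eta=1$ near $0$. The fields
$$\nabla^\perp\big[\psi-\eta(x/\rho)(\psi-\psi(0))\big]$$
vanish near $0$, are bounded in $H^1$, and converge in $L^2$ to $\nabla^\perp\psi$ as $\rho\to0$. So this subspace is weakly dense in $V$, and hence dense.

Let $R_n=(1+A_n)^{-1}P_n$ and $R=(1-\Delta)^{-1}P$. Then $R_n\varphi$ is the $H^1$-orthogonal projection of $R\varphi$ onto $V_n$. By the density just proved, $R_n\varphi\to R\varphi$ in $H^1$.

These operators are self-adjoint on $L^2$ with spectrum in $[0,1]$. By polynomial approximation, $f(R_n)\to f(R)$ strongly for every $f\in C[0,1]$. Now $S_n(t)P_n=R_nf(R_n)$ for $f(x)=x^{-1}e^{-t(1/x-1)}$, and the $R_n$ are uniformly bounded from $L^2$ to $H^1$. This proves the first claim. The second follows from (2.2) by dominated convergence. ∎

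We use the following theorem of Gallagher and Gallay [GG, Theorem 1.1].

> For a finite measure $\omega_0$, the vorticity equation on $\mathbb R^2$ has at most one mild solution $\omega\in C((0,T);L^1\cap L^\infty)$ that is bounded in $L^1$ and converges weak-$*$ to $\omega_0$ as $t\to0$.

**Lemma 7.** *If $\omega_0$ is a finite measure, there is only one $L^4$-mild solution on $\mathbb R^2$ with datum $\mathcal K*\omega_0$.*

*Proof.* By Theorem A and (2.8) with $r=8/3$, such a solution and its vorticity $\omega$ satisfy
$$\|u\otimes u\|_{4/3}\le Ct^{-1/4},\qquad\|u\omega\|_{4/3}\le Ct^{-3/4}.$$
Since $\operatorname{curl}\operatorname{div}(u\otimes u)=\operatorname{div}(u\omega)$,
$$\omega(t)=e^{t\Delta}\omega_0-\int_0^te^{(t-s)\Delta}\operatorname{div}(u\omega)\,ds.\tag{5.1}$$
Use the first form of the nonlinearity for $s<t/2$ and the second for $s>t/2$:
$$\|\omega(t)\|_{4/3}\le Ct^{-1/4}+C\int_0^{t/2}\frac{s^{-1/4}}{t-s}\,ds+C\int_{t/2}^t\frac{s^{-3/4}}{(t-s)^{1/2}}\,ds\le Ct^{-1/4}.$$
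Hence $\|u\omega\|_1\le\|u\|_4\|\omega\|_{4/3}\le Ct^{-1/2}$.

Now (5.1) and (2.8) show that $\omega$ is bounded in $L^1$, is continuous in $L^1\cap L^\infty$ for $t>0$, and converges weak-$*$ to $\omega_0$. The quoted theorem determines $\omega$, and hence $u$. ∎

*Proof of Theorem C.* Put $u_0=\mathcal K*\omega_0$ and $a_n(t)=S_n(t)u_{0,\varepsilon_n}$.

For $\varphi\in C_c^\infty$, the fields $S_n(t)P_n\varphi$ are bounded in every $L^q$, $1<q<\infty$. By Lemma 6 and interpolation, they converge in $L^{4/3}\cap L^4$. The data converge weakly in $L^4+L^{4/3}$. By duality, $a_n(t)\to e^{t\Delta}u_0$ in distributions.

This convergence holds in $L^4_{\rm loc}$. Indeed, for any $T\ge t$, (3.3) writes $a_n(t)$ as a term of size $O(T^{-1/4})$ in $L^4$ plus a term $c(t)=S_n(t/2)c(t/2)$ that is bounded in $H^1$ uniformly in $n$.

Theorem A gives $\|u_{\varepsilon_n}(t)\|_4\le Ct^{-1/4}$, uniformly in $n$. By Lemma 3, along a subsequence, $u_{\varepsilon_n}(t)$ converges in $L^4_{\rm loc}$ to some $u(t)$ for every $t>0$. By Lemma 6, $u$ is an $L^4$-mild solution on $\mathbb R^2$ with datum $u_0$. Lemma 7 identifies this limit, so the whole family converges. ∎

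## 6. Proof of Theorem D

### 6.1 Convergence

As in [GM], let $U(t)=\alpha\chi\Theta(1+t)$. It satisfies $|U|\le C/(\sqrt t+|x|)$, and $\|U(t)-\alpha\Theta(t)\|_p=O(1/t)$ for $p\ge2$ as $t\to\infty$.

The field $U$ is a radial multiple of $x^\perp$. So $U\cdot\nabla U$ is a gradient and $\mathcal D(U\otimes U)=0$.

The field $\Delta U-\partial_tU$ is also a radial multiple of $x^\perp$. It is supported in a fixed annulus and is $O(1/(1+t))$. It is therefore $\nabla^\perp$ of a radial function of the same size, supported in a fixed disc. Thus it equals $\operatorname{div}\mathcal R$ for a tensor $\mathcal R$ with $\|\mathcal R(t)\|\le C/(1+t)$.

Put $y=u-U$ and $z=S(t)y_0$. Then
$$y=z+w,\qquad w=\mathcal DF,\qquad F=\mathcal R-U\otimes y-y\otimes U-y\otimes y.\tag{6.1}$$
Theorem A gives $\|F(t)\|\le Ct^{-1/2}$ for all $t>0$. By (2.3) and (2.4),
$$\|w(t)\|_p\le C_pt^{\frac1p-\frac12}\quad(2\le p<\infty),\qquad\|w(t)\|^2\le C\sqrt t\,\|\nabla w(t)\|\quad\text{for a.e. }t.\tag{6.2}$$

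By (1.2), the first two bounds in (3.1) hold for $y_0$ with an extra factor $o(1)$ as $\lambda\to0$. Hence $\|z(t)\|_p=o(t^{1/p-1/2})$ for $2<p<\infty$, and $\varepsilon^{-1}y_0(\cdot/\varepsilon)\to0$ in $L^{4/3}+L^4$.

Now rescale by (1.1). The data of $u^\varepsilon$ are bounded in $L^{2,\infty}$ and converge to $\alpha\mathcal K$. By Theorem C, $u^\varepsilon(1)\to\alpha\Theta(1)$ in $L^4_{\rm loc}$. Also $U^\varepsilon(1)\to\alpha\Theta(1)$ and $z^\varepsilon(1)\to0$ in $L^4$. So $w^\varepsilon(1)\to0$ in $L^2_{\rm loc}$. In the original variables,
$$\int_{|x|\le\rho\sqrt t}|w(t)|^2dx\to0\qquad\text{for every }\rho>0.$$
Since $\|w\|$ is bounded and $|U|\le C/(\sqrt t+|x|)$, it follows that $\|w\otimes U\|=o(t^{-1/2})$.

Write
$$F=-u\otimes w+\big(\mathcal R-u\otimes z-z\otimes U-w\otimes U\big).$$
The first term does not contribute to (2.5), and the bracket is $o(t^{-1/2})$ in $L^2$. Hence $E=\|w\|^2$ satisfies $E'+\|\nabla w\|^2\le o(1/t)$. By (6.2), for some $\gamma>0$,
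$$\frac{dE}{d\log t}+\gamma E^2\le o(1).$$
Therefore $E\to0$. Interpolation with (6.2) proves part 1. If $y_0\in L^2_\sigma$, then $\|z(t)\|\to0$ because $A$ is injective. This proves part 2.

### 6.2 A linear uniqueness lemma

Let $\Xi=\operatorname{curl}\Theta$, which is the heat kernel. The vorticity equation linearised at $\alpha\Theta$ is
$$\partial_t\zeta-\Delta\zeta+\alpha\operatorname{div}\big(\Theta\zeta+(\mathcal K*\zeta)\,\Xi\big)=0.\tag{6.3}$$
Define the weighted norm of the self-similar profile by
$$[\zeta]_t=\big\|(1+|\xi|^2)^{3/2}\,t\,\zeta(\sqrt t\,\xi,t)\big\|_{L^2_\xi}.$$
We use the linear stability theorem of Gallay and Wayne [GW, §4].

> For every $\alpha\in\mathbb R$ and $0<\nu<\frac12$ there is $C$ such that solutions of (6.3) in this weighted space with $\int\zeta=0$ satisfy $[\zeta]_t\le C(s/t)^\nu[\zeta]_s$ for $0<s<t$.

**Lemma 8.** *Let $0<\mu<\frac12$. Suppose that, on $\mathbb R^2\times(0,1]$, we have $\|W(t)\|_4\le t^{-\mu-1/4}$ and $W=-\mathcal DG$, where $G=\alpha(\Theta\otimes W+W\otimes\Theta)$. Then $W=0$.*

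*Proof.* By (2.3), $\|W(t)\|\le Ct^{-\mu}$. On $[t/2,t]$ the equation is linear, with smooth coefficients obeying scale-invariant bounds. Parabolic smoothing shows that $\zeta=\operatorname{curl}W$ satisfies
$$\|\zeta\|\le Ct^{-\mu-1/2},\qquad\|\zeta\|_\infty\le Ct^{-\mu-1}.$$
Put $J=\alpha(\Theta\zeta+W\Xi)$. Then $\operatorname{curl}\operatorname{div}G=\operatorname{div}J$, so
$$\zeta(t)=-\int_0^te^{(t-s)\Delta}\operatorname{div}J\,ds.$$
We have $\|G\|_{4/3}\le Ct^{-\mu-1/4}$ and $\|J\|_{4/3}\le Ct^{-\mu-3/4}$. Splitting the integral at $t/2$, as in Lemma 7, gives $\|\zeta\|_{4/3}\le Ct^{-\mu-1/4}$. Hence $\|J\|_1\le Ct^{-\mu-1/2}$, which is integrable at $0$. It follows that $\|\zeta\|_1\le Ct^{-\mu}$ and $\int\zeta=0$.

Let $\rho_t=\sqrt t+|x|$. For $k\ge1$, the Gaussian kernel gives
$$\|\rho_t^k\,e^{(t-s)\Delta}\operatorname{div}J(s)\|_1\le C_k(t-s)^{-1/2}\big(\|\rho_s^kJ(s)\|_1+t^{k/2}\|J(s)\|_1\big).$$
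Since $|\Theta(s)|\le C/\rho_s$,
$$\|\rho_s^kJ(s)\|_1\le C\|\rho_s^{k-1}\zeta(s)\|_1+C_ks^{\frac{k-1}2-\mu}.$$
By induction, $\|\rho_t^k\zeta(t)\|_1\le C_kt^{k/2-\mu}$ for all $k$. The case $k=6$ and the $L^\infty$ bound give $[\zeta]_t\le Ct^{-\mu}$.

Since $W=\mathcal K*\zeta$, the function $\zeta$ solves (6.3). Choose $\nu\in(\mu,\frac12)$. Then $[\zeta]_t\le Ct^{-\nu}s^{\nu-\mu}$, which tends to $0$ as $s\to0$. ∎

### 6.3 The rate

Let $\mu=\frac1q-\frac12\in(0,\frac12)$. By (2.1), (2.3) and the bound $\|\mathcal R(s)\|\le Cs^{-\mu-1/2}$,
$$\|z(t)+\mathcal D\mathcal R(t)\|_4\le Ct^{-\mu-1/4}.\tag{6.4}$$
The function $Y(t)=t^{\mu+1/4}\|y(t)\|_4$ is continuous and tends to $0$ as $t\to0$. We claim that it is bounded.

If it is not, there are times $T_n\to\infty$ with $Y_n=Y(T_n)=\max_{t\le T_n}Y(t)\to\infty$. Put $\varepsilon_n=T_n^{-1/2}$ and $y_n=T_n^\mu Y_n^{-1}y^{\varepsilon_n}$. Then
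$$\|y_n(t)\|_4\le t^{-\mu-1/4}\quad(0<t\le1),\qquad\|y_n(1)\|_4=1.$$
By (6.1), $y_n=h_n-\mathcal D_nG_n$, where $h_n$ is the rescaled and normalised $z+\mathcal D\mathcal R$, and
$$G_n=U^{\varepsilon_n}\otimes y_n+y_n\otimes U^{\varepsilon_n}+y^{\varepsilon_n}\otimes y_n,\qquad\|G_n(s)\|\le Cs^{-\mu-1/2}.$$
By (6.4), $h_n(t)\to0$ in $L^4$. By Lemma 3, along a subsequence, $y_n(t)\to W(t)$ in $L^4_{\rm loc}$ for every $t\in(0,1]$.

For each $s$ we have $U^{\varepsilon_n}(s)\to\alpha\Theta(s)$ in $L^4(\mathbb R^2)$. By part 1, $y^{\varepsilon_n}(s)\to0$ in $L^4(\mathbb R^2)$. Therefore
$$G_n(s)\to\alpha(\Theta\otimes W+W\otimes\Theta)(s)\quad\text{strongly in }L^2.$$
By Lemma 6, $W$ satisfies the hypotheses of Lemma 8, so $W=0$. Thus $\|G_n(s)\|\to0$ for every $s$. Dominated convergence in (2.3) gives $\|y_n(1)\|_4\to0$, a contradiction.

So $Y$ is bounded, and $\|F(t)\|\le Ct^{-\mu-1/2}$. By (6.1), (2.1) and (2.3),
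$$\|y(t)\|_p\le C_pt^{\frac1p-\frac12-\mu}=C_pt^{\frac1p-\frac1q}\qquad(2\le p<\infty).$$
This proves part 3. ∎
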